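\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{clm}[thm]{Claim}
\newtheorem*{mthm*}{Main theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nrmk}[thm]{Remark}
\newtheorem{nt}[thm]{Notations}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\gon}{gon}
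\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rel}{rel}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title{Irrationality of products of very general curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the degree of irrationality of a product of $n$ very general complex curves of genus $g$ is comparable to $g^n$, with constants depending only on $n$. More generally, a curve which dominates very general curves of genera $g_1,\dots,g_n$ has gonality at least $c\,g_1\cdots g_n$, where $c>0$ depends only on $n$ and on the ratio $\log\max g_j/\log\min g_j$. The same induction gives multiplicative lower bounds for the degrees of all subvarieties of the product, and a criterion for a finite set to impose independent conditions on its canonical system. When the ratio is bounded, all three results are optimal up to a constant factor.
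\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be an irreducible complex projective variety of dimension $n$. Its \emph{degree of irrationality} $\irr(X)$ is the least degree of a dominant rational map $X\dashrightarrow\PP^n$. For curves this is the gonality, which equals $\lfloor (g+3)/2\rfloor$ for a general curve of genus $g$. In higher dimension, good lower bounds are known for few classes of varieties, notably hypersurfaces \cite{BDELU} and complete intersections \cite{CCZ} of large degree.

When $X=C_1\times\dots\times C_n$ is a product of curves, one has
\[
\max_j\gon(C_j)\le\irr(X)\le\gon(C_1)\cdots\gon(C_n).
\]
For $n=2$, N. Chen and O. Martin \cite{CM} proved that the upper bound is attained by most pairs of curves whose genera are large compared with their gonalities. Such curves are special in moduli, and they conjecture that equality also holds for very general curves \cite[\S4]{primer}. R. Lazarsfeld and Martin conjectured that a curve dominating two very general curves of genera $g_1,g_2$ has gonality at least a constant multiple of $g_1g_2$, and they proved a bound of this shape for its genus \cite[Conjecture C and Theorem B]{LM}. To our knowledge, the lower bounds in the literature for this gonality, and for $\irr(X)$, grow only linearly with the genera.

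In this article we determine the order of growth for any number of factors. If the $C_j$ are very general of genus $g\ge2$, then
\[
c_n\,g^n\le\irr(C_1\times\dots\times C_n)\le\lfloor(g+3)/2\rfloor^n
\]
with $c_n>0$ depending only on $n$. The lower bound holds for the gonality of every curve dominating all the factors, and it extends to unequal genera. We do not obtain the exact value of $\irr(X)$.

By a standard trace argument (see \cite{Ba,BDELU}), the problem is to show that the canonical system separates large finite sets. For complete intersections, this is done in \cite{CCZ} by bounding the degrees of subvarieties from below and applying vanishing theorems to an adjoint bundle on an ambient variety. For a product of general curves no such ambient variety is available, and $K_X$ has no positivity to spare. We create the missing positivity. A linear relation among points of $X$ can be differentiated with respect to the moduli of one factor, and the resulting relations multiply so quickly that they force a relation for a more positive bundle on that factor.

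\section{Main results}

\subsection{Multiplicative bounds}

Let $C_1,\dots,C_n$ be very general complex curves of genera $g_j\ge2$ (see Notations \ref{nt} for the precise condition), and let $\tau\ge2$ be an integer such that
\[
\max_j g_j\le(\min_j g_j)^\tau .
\]
Put $X=C_1\times\dots\times C_n$ and $[n]=\{1,\dots,n\}$. Let $F_j$ be the numerical class of a fibre of the projection $p_j\colon X\to C_j$, and let $H=\sum_j g_jF_j$. For $S\subseteq[n]$ we write $g_S=\prod_{j\in S}g_j$. An \emph{$S$-fibre} is a fibre of the projection $X\to\prod_{j\notin S}C_j$. For an irreducible subvariety $V\subseteq X$, let $S(V)$ be the set of $j$ such that $p_j$ is not constant on $V$.

\begin{mthm*}
There is an integer $a$, depending only on $n$, such that the following hold with $c=\tau^{-a}$:
\begin{enumerate}
\item every curve dominating all the $C_j$ has gonality at least $c\,g_1\cdots g_n$ (Theorem \ref{thm main});
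\item every irreducible subvariety $V\subseteq X$ satisfies $H^{\dim V}\cdot V\ge c\,g_{S(V)}$ (Lemma \ref{lem degree});
\item a finite subset of $X$ which has at most $c\,g_S$ points on each $S$-fibre, for every $S\neq\emptyset$, imposes independent conditions on $H^0(X,K_X)$ (Theorem \ref{thm separation}).
\end{enumerate}
\end{mthm*}

For equal genera one takes $\tau=2$. For bounded $\tau$, the three statements are optimal up to the value of $c$. For (1) and (2), consider a component of the fibre product over $\PP^1$ of pencils of minimal degree on the factors. For (3), note that the restriction of $H^0(X,K_X)$ to an $S$-fibre has dimension $g_S$. For arbitrary genera, the loss is at most a power of $\log\max_j g_j$.

\subsection{Applications}\mbox{}

\medskip
\noindent
(I) The degree of irrationality of $X$, its stable version $\min_N\irr(X\times\PP^N)$, and the connecting gonality of $X$ (the least gonality of an irreducible curve through two general points) all lie between $c\,g_1\cdots g_n$ and $g_1\cdots g_n$. The lower bound also holds for the degree of irrationality of any variety dominating $X$. See Corollary \ref{cor irr}. By contrast, $X$ is covered by curves of gonality $\min_j\gon(C_j)$, so these bounds cannot be reached through the covering gonality.

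\medskip
\noindent
(II) Part (1) is the analogue for $n$ curves of the conjecture of Lazarsfeld and Martin, and it proves this analogue whenever the genera are bounded by fixed powers of one another. The projective line can moreover be replaced by any curve $B$: if the $C_j$ are very general with respect to $B$, then a cover of $B$ which dominates all of them has degree at least $c\,g_1\cdots g_n$, with $c$ independent of $B$.

\subsection{Layout of the article}

The three parts of the main theorem are proved together by induction on $n$. Part (1) for fewer than $n$ curves, in the form (II), implies part (2). This implies part (3), which in turn implies part (1) for $n$ curves.

Section \ref{sec generic} collects what we need about a very general curve. We describe Schiffer variations as derivations, extend to vector bundles the spectral bound on gonality of P. Li and S.-T. Yau \cite{LY}, and recall a theorem of A. Kouvidakis \cite{Ko}.

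In Section \ref{sec seshadri} we bound the degrees of subvarieties and deduce that the sets in (3) have large Seshadri constants. The argument follows the pattern of Faltings' product theorem \cite{Fa} and of \cite{De,EKL}, with Schiffer derivations in place of vector fields. We then convert this bound into an interpolation statement for suitable vector bundles, using Frobenius as in \cite{MS}.

Section \ref{sec relations} contains the main new step, Proposition \ref{prop step}. It turns relations for the canonical bundle of one factor into relations for the bundles of Section \ref{sec seshadri}. Applying it to each factor gives part (3).

Finally, in Section \ref{sec proof} we produce a relation from a cover of small degree, by the method of L. Ein \cite{Ein} and C. Voisin \cite{Vo} which was adapted to correspondences in \cite{LM}, and we close the induction.

\section{Generic curves}\label{sec generic}

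This section contains the three consequences of genericity on which the proof rests.

\begin{nt}\label{nt}
Curves are smooth, connected and projective over $\CC$, except that an \emph{irreducible curve in} a variety may be singular. Let $\kk_0\subset\CC$ be a countable algebraically closed field. We call $(C_1,\dots,C_n)$ \emph{generic over $\kk_0$} if the corresponding point of $\prod_jM_{g_j}$ lies on no proper closed subvariety defined over $\kk_0$. We assume this throughout. A single curve is \emph{generic} if it is generic over $\overline\QQ$. Any two generic curves of the same genus are conjugate under an automorphism of the field $\CC$.

Let $\kk_j\subset\CC$ be the algebraic closure of the field of moduli of $C_j$, and fix a model of $C_j$ over $\kk_j$. The fields $\kk_0,\dots,\kk_n$ are algebraically independent over $\overline\QQ$. In particular, $(C_i)_{i\ne j}$ is generic over $\kk_j$. We denote by $\kk_j'$ the algebraic closure of the compositum of the $\kk_i$ with $0\le i\le n$ and $i\ne j$.
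\end{nt}

\subsection{Schiffer derivations}

Choose transcendence bases of $\kk_0,\dots,\kk_n$ and extend their union to a transcendence basis of $\CC$. For $j\ge1$, let $\Theta_j$ be the complex span of the $3g_j-3$ partial derivatives with respect to the basis of $\kk_j$. Its elements are derivations of the field $\CC$ which vanish on $\kk'_j$.

A derivation of $\CC$ extends locally to $\cO_{C_j}$, and the obstruction to a global extension is its Kodaira--Spencer class in $H^1(C_j,T_{C_j})$. The resulting map $\Theta_j\to H^1(C_j,T_{C_j})$ is bijective, since in characteristic zero a dominant generically finite map to the moduli stack is generically \'etale. A derivation of $\CC(C_j)$ is called \emph{regular} at a point if it preserves the local ring there.

\begin{lem}\label{lem schiffer}
Let $a\in C_j$ and let $z$ be a local parameter at $a$. There is a derivation $\delta_{j,a}$ of $\CC(C_j)$, extending an element of $\Theta_j$, which is regular outside $a$ and such that $\delta_{j,a}-z^{-1}\partial_z$ is regular at $a$.

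If $P\subseteq C_j$ is infinite, then the complex span of the $\delta_{j,a}$ with $a\in P$ maps onto $\Theta_j$, and it contains every rational vector field whose poles are simple and lie in $P$.
\end{lem}

\begin{proof}
The principal part $z^{-1}\partial_z$ defines a class in $H^1(T_{C_j})$. Take the element of $\Theta_j$ with this class and extend it in any way to $\CC(C_j)$. At each point, this extension differs from a regular one by a principal part of a vector field, and these principal parts represent the Kodaira--Spencer class. Subtracting a suitable rational vector field therefore gives $\delta_{j,a}$.

Under Serre duality, the class of $z^{-1}\partial_z$ is evaluation of quadratic differentials at $a$. These classes span $H^1(T_{C_j})$ as $a$ runs through $P$. Finally, let $\xi$ be a vector field as in the statement, and choose constants $c_a$ such that $\xi-\sum c_a\delta_{j,a}$ is everywhere regular. Its restriction to $\CC$ lies in $\Theta_j$ and has zero Kodaira--Spencer class, so it vanishes. Thus $\xi-\sum c_a\delta_{j,a}$ is a regular vector field, hence zero.
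\end{proof}

If $X'$ is a variety defined over $\kk'_j$, then $\delta_{j,a}$ extends to $C_j\times X'$ by acting trivially on the functions of $X'$ defined over $\kk_j'$. It has a simple pole along $\{a\}\times X'$ and is regular elsewhere. In the same way it acts on the pullback of any vector bundle on $X'$ defined over $\kk'_j$.

\subsection{Bundles of small slope}

We use the following results. The norm $\|\cdot\|$ is the Hilbert--Schmidt norm.

\begin{fact}\label{fact analysis}
$\,$
\begin{enumerate}
\item \textup{(\cite{NS,Do})} A stable bundle of slope $\mu$ on a compact Riemann surface with area form $dA$ has a Hermitian metric whose Chern curvature $F_\nabla$ satisfies $iF_\nabla=(2\pi\mu/\!\int dA)\,dA\cdot\mathrm{Id}$.
\item \textup{(\cite{AY})} Linear maps $A,B$ between two finite-dimensional Hilbert spaces satisfy
\[\|(A^*A)^{1/2}-(B^*B)^{1/2}\|\le\sqrt2\,\|A-B\|.\]
\item \textup{(\cite{WX})} For every $\epsilon>0$, the Weil--Petersson probability that a closed hyperbolic surface of genus $g$ has first non-zero Laplace eigenvalue $\lambda_1>3/16-\epsilon$ tends to $1$ as $g\to\infty$. \qed
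\end{enumerate}
\end{fact}

\begin{prop}\label{prop small slope}
There is an absolute constant $g_*\ge200$ with the following property. Let $C$ be a generic curve of genus $g\ge g_*$, and let $\cE$ be a vector bundle on $C$ whose Harder--Narasimhan slopes are all at most $(g-1)/32$. Then $h^0(\cE)\le2\rk\cE$.
\end{prop}

\begin{proof}
The non-generic curves form a set of measure zero, so for large $g$ some generic curve has $\lambda_1\ge1/8$. The statement is invariant under automorphisms of $\CC$, so we may assume that $C$ is this curve. Filtering $\cE$, we may also assume that it is stable, of rank $r$ and slope $\mu\le(g-1)/32$.

Give $\cE$ the metric of Fact \ref{fact analysis}(1) for the hyperbolic area form, whose total mass is $4\pi(g-1)$. Integrals will be taken for the associated probability measure. For a holomorphic section $s$, integrating $\partial\bar\partial|s|^2$ gives
\[
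\int|\nabla s|^2=\frac{\mu}{2g-2}\int|s|^2\le\frac1{64}\int|s|^2 .
\]
Put $h=h^0(\cE)$ and equip $H^0(\cE)$ with the $L^2$ product. Let $e_x\colon H^0(\cE)\to\cE_x$ be evaluation at $x$, and let $R(x)=(e_x^*e_x)^{1/2}$. Then $\int R^2=\mathrm{Id}$ and $\int\|\nabla e\|^2\le h/64$. By Fact \ref{fact analysis}(2) and parallel transport, $R$ is Lipschitz and $\|dR\|^2\le2\|\nabla e\|^2$ almost everywhere. Writing $\overline R=\int R$, the Poincar\'e inequality gives
\[
h-\|\overline R\|^2=\int\|R-\overline R\|^2\le8\int\|dR\|^2\le h/4 .
\]
By Cauchy--Schwarz, $\int R^2=\mathrm{Id}$ implies $0\le\overline R\le\mathrm{Id}$. Since $R(x)$ has rank at most $r$, we get
\[
\tfrac34h\le\|\overline R\|^2\le\tr\overline R\le\sqrt r\int\|R\|\le\sqrt{rh}.
\]
Hence $h\le16r/9$.
\end{proof}

\subsection{Auxiliary curves}

Let $C$ be a curve of genus $g\ge2$. On $C\times C$, let $\Delta$ be the diagonal and let $f$ be the sum of the classes of the fibres of the two projections.

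\begin{fact}[{\cite{Ko}, see also \cite[\S1.5.B]{La}}]\label{fact kouvidakis}
If $C$ is very general, then $(t+1)f-\Delta$ is ample for every $t>g/\lfloor\sqrt g\rfloor$. \qed
\end{fact}

By conjugation, this holds for every generic curve.

\begin{lem}\label{lem aux}
Let $P\subset C_j$ be finite. There is a smooth ample curve $\Gamma\subset C_j\times C_j$, defined over $\kk_j$ and disjoint from $P\times P$, whose projections $u,v\colon\Gamma\to C_j$ are \'etale over $P$ and have the same degree $\gamma$, and such that $\Gamma\cdot\Delta\ge\gamma\sqrt{g_j}$.
\end{lem}

\begin{proof}
Write $g=g_j$ and choose a rational number $t$ with $g/\lfloor\sqrt g\rfloor<t\le2\sqrt g$. Some multiple $b((t+1)f-\Delta)$ is the class of a very ample line bundle defined over $\kk_j$. Its members have $\gamma=bt$ and $\Gamma\cdot\Delta=b(2t+2g)\ge\gamma\sqrt g$. The other conditions hold on a non-empty open subset of the linear system, and the $\kk_j$-points are Zariski dense.
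\end{proof}

We call such a $\Gamma$ an \emph{auxiliary curve for $P$}.

\section{Degrees and Seshadri constants}\label{sec seshadri}

Here we draw the numerical consequences of the induction hypothesis. From now on, a \emph{controlled constant} is a number $\tau^a$, where $a$ is a positive integer depending only on $n$. As $\tau\ge2$, any polynomial expression in controlled constants which depends only on $n$ is bounded by a controlled constant.

In this section and the next we assume Theorem \ref{thm main} for fewer than $n$ curves. Taking $C_j$ as the base curve, we obtain a controlled constant $\Lambda$ such that:
\begin{itemize}
\item[$(*)$] if $j\notin S$ and a curve $W$ dominates $C_j$ and all the $C_i$ with $i\in S$, then $\deg(W\to C_j)\ge g_S/\Lambda$.
\end{itemize}

\subsection{Degrees of subvarieties}

\begin{lem}\label{lem degree}
An irreducible subvariety $V\subseteq X$ of dimension $d$ satisfies $H^d\cdot V\ge\Lambda^{-d}g_{S(V)}$.
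\end{lem}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Choose $j\in S(V)$, and let $\widetilde V\to W\to C_j$ be the Stein factorization of $p_j$ on the normalization of $V$. A general fibre of $\widetilde V\to W$ is irreducible and maps birationally onto a subvariety $V'\subset V$ of dimension $d-1$. Put $S=S(V)\setminus(S(V')\cup\{j\})$. For $i\in S$, the map $p_i$ is constant on the general fibres of $\widetilde V\to W$, so it induces a non-constant map $W\to C_i$. By $(*)$,
\[
H^d\cdot V\ge g_j\,F_j\cdot H^{d-1}\cdot V=g_j\deg(W\to C_j)\,(H^{d-1}\cdot V')\ge g_j\cdot\frac{g_S}{\Lambda}\cdot\frac{g_{S(V')}}{\Lambda^{d-1}}.\qedhere
\]
\end{proof}

\subsection{Sparse sets}

\begin{defn}
A finite set $Z\subset X$ is \emph{$D$-sparse} if, for every non-empty $S\subseteq[n]$, each $S$-fibre contains at most $g_S/D$ points of $Z$.
\end{defn}

Taking $S=\{j\}$, we see that a non-empty $D$-sparse set can only exist if $g_j\ge D$ for all $j$.

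\begin{prop}\label{prop seshadri}
For every controlled constant $M$ there is a controlled constant $D$ such that, for every $D$-sparse set $Z$ and every irreducible curve $Y$ in $X$,
\[
H\cdot Y\ge M\sum_{z\in Z}\mult_zY .
\]
\end{prop}

\begin{proof}
Increasing $M$, we may assume that $M>n!\,\Lambda^n$. Take $D>(2(n+1)M)^n$. These inequalities persist when $n$ is decreased. We may therefore replace $X$ by the $S(Y)$-fibre containing $Y$, and $Z$ by its intersection with that fibre. So we assume that $S(Y)=[n]$ and $0<|Z|\le g_{[n]}/D$.

Let $w$ be a large multiple of $2M$ and let $L$ be a line bundle of class $wH/2M$. Then
\[
h^0(L)=(w/2M)^ng_{[n]}+O(w^{n-1}),
\]
while vanishing to order $(n+1)w$ on $Z$ imposes at most $|Z|((n+1)w)^n$ conditions. By the choice of $D$, some non-zero $\sigma\in H^0(L)$ vanishes to this order at every point of $Z$.

Put $\Theta=\bigoplus_j\Theta_j$. Let $\cD$ be the sheaf of derivations of $\cO_X$ whose restriction to $\CC$ lies in $\cO_X\otimes\Theta$. It is an extension of $\cO_X\otimes\Theta$ by $T_X$. By Lemma \ref{lem schiffer}, it is generated at each point $x$ by the $\delta_{j,a}$ with $a\neq p_j(x)$.

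Let $I_{-1}=0$, let $I_0\simeq L^{-1}$ be the ideal sheaf of $\sigma$, and let $I_{t+1}$ be the ideal sheaf generated by $I_t$ and $\cD(I_t)$. By the Leibniz rule these ideals are coherent, and there are $\cO_X$-linear surjections
\[
\cD^{\otimes t}\otimes L^{-1}\longrightarrow I_t/I_{t-1}.
\]
A derivation lowers orders of vanishing by at most one, so $I_{nw}\subseteq\fm_z^w$ for all $z\in Z$.

\begin{clm}\label{clm nef}
Let $t\le nw$ and let $\psi\colon Y'\to X$ be a morphism from a curve. Every invertible quotient of $\psi^*I_t$ has degree at least $-(w/M)\deg\psi^*H$.
\end{clm}

\begin{proof}
Let $\mathcal N$ be such a quotient, and let $t'\le t$ be least such that $\psi^*I_{t'}\to\mathcal N$ is non-zero. We obtain a non-zero map $\psi^*(\cD^{\otimes t'}\otimes L^{-1})\to\mathcal N$. The $\delta_{j,a}$ which are regular at a chosen point of $\psi(Y')$ give a generically surjective map to $\psi^*\cD$ from a sum of line bundles of degrees $-\deg\psi^*F_j$. Hence
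\[
\deg\mathcal N\ge-\deg\psi^*L-nw\max_j\deg\psi^*F_j .
\]
Since $g_j\ge D\ge2nM$, each of the two terms subtracted is at most $(w/2M)\deg\psi^*H$.
\end{proof}

\begin{clm}\label{clm not contained}
The curve $Y$ is not contained in the zero locus of $I_{nw}$.
\end{clm}

\begin{proof}
Suppose that it is. Choose a chain $Y\subseteq V_n\subseteq\dots\subseteq V_0$ in which $V_i$ is an irreducible component of the zero locus of $I_{iw}$. The dimensions lie between $1$ and $n-1$, so $V_i=V_{i+1}$ for some $i$. Call this variety $V$, let $b\ge1$ be its codimension, and put $I=I_{iw}$. All partial derivatives of order at most $w$ of the sections of $I$ vanish on $V$. Hence the Samuel multiplicity $e$ of $I$ at the generic point of $V$ is at least $w^b$.

Let $E$ be the exceptional divisor of the blow-up of $I$, and denote the pullback of $H$ again by $H$. By Claim \ref{clm nef}, the class $\xi=(w/M)H-E$ is nef. Therefore
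\[
(w/M)^bH^n\ge\big((\xi+E)^b-\xi^b\big)\cdot H^{n-b}\ge E\cdot\xi^{b-1}\cdot H^{n-b}\ge e\,(H^{n-b}\cdot V).
\]
The middle inequality holds because $\xi$ and $\xi+E$ are nef and $E$ is effective. For the last one, keep only the components of $E$ which dominate $V$, and use \cite[\S4.3]{Fu}.

Now $H^n=n!\,g_{[n]}$, and $S(V)=[n]$ because $V$ contains $Y$. Lemma \ref{lem degree} then gives $n!/M^b\ge\Lambda^{-n}$, contrary to the choice of $M$.
\end{proof}

Let $Y'$ be the normalization of $Y$. By Claim \ref{clm not contained}, the ideal $I_{nw}\cO_{Y'}$ is invertible, and its degree is at most $-w\sum_z\mult_zY$. The proposition now follows from Claim \ref{clm nef}.
\end{proof}

\subsection{Interpolation by vector bundles}

For a finite subset $Z$ of a smooth variety, $mZ$ denotes the subscheme defined by the $m$-th power of its ideal sheaf $I_Z$. The point of the next statement is that the degrees $d_j$ may be much smaller than the genera.

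\begin{prop}\label{prop interpolation}
Let $\Gamma_j$ be a curve of positive genus defined over $\kk_j$, and let $L_j$ be a line bundle of degree $d_j>0$ on it, for $1\le j\le n$. Put $L=L_1\boxtimes\dots\boxtimes L_n$. Let $Z\subset\prod_j\Gamma_j$ be finite and let $m\ge1$. Suppose that
\[
L\cdot Y\ge(m+n+1)\sum_{z\in Z}\mult_zY
\]
for every irreducible curve $Y$ in $\prod_j\Gamma_j$. Then there are an integer $q\ge1$ and vector bundles $Q_j$ of rank $q$ on $\Gamma_j$, defined over $\kk_j$, such that:
\begin{enumerate}
\item $H^1(Q_j)=0$ and $h^0(Q_j)\le qd_j$;
\item for $Q=Q_1\boxtimes\dots\boxtimes Q_n$, the restriction $H^0(Q)\to H^0(Q|_{mZ})$ is surjective.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E$ be the exceptional divisor of the blow-up of $Z$. Since $L$ is ample and $L-(m+n+1)E$ is nef, $L-(m+n)E$ is ample. Spread out the curves, the line bundles and the points over a regular finitely generated ring $A\subset\CC$, keeping the points disjoint and this class relatively ample. Let $\widehat A$ be the completion of $A$ at a maximal ideal.

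We first work over the finite residue field of $\widehat A$. Let $q$ be a large power of its cardinality and let $\Fr$ be the $q$-th power Frobenius. Put $Q_j=\Fr_*(L_j^q)$. This bundle has rank $q$ and satisfies (1), and $Q=\Fr_*(L^q)$. By the projection formula, the map in (2) is the restriction of sections of $L^q$ to the scheme $\Fr^{-1}(mZ)$. In local coordinates this scheme is defined by $(x_1^q,\dots,x_n^q)^m$, so it is contained in $q(m+n)Z$. Serre vanishing on the blow-up gives $H^1(L^q\otimes I_Z^{q(m+n)})=0$ for large $q$, which proves (2).

Vector bundles on curves are unobstructed, so by Grothendieck's existence theorem the $Q_j$ lift to $\widehat A$. Their sections lift because $H^1(Q_j)=0$. By Nakayama's lemma, (1) and (2) hold over $\widehat A$. Hence they hold over an algebraically closed field $\Omega$ containing both $\widehat A$ and $\CC$ compatibly over $A$.

Finally, the bundle $Q_j$ over $\Omega$ is a member of a family parametrized by a $\kk_j$-variety $B_j$. Conditions (1) and (2) hold on a non-empty open subset of $\prod_j(B_j)_\Omega$. As the $\kk_j$ are algebraically closed, $\prod_jB_j(\kk_j)$ is Zariski dense in this product, so it meets that open subset.
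\end{proof}

\section{Relations among points}\label{sec relations}

The goal of this section is to prove that the canonical system separates sparse sets. For a vector bundle $Q$ on a projective variety and a finite subscheme $T$, let
\[
\rel(Q,T)=\dim\operatorname{coker}\big(H^0(Q)\to H^0(Q|_T)\big).
\]
This is the number of independent linear relations among the conditions imposed by $T$. We first express these relations as vector-valued rational functions on one factor.

\subsection{The sheaf of relations}

Let $C$ be a curve with function field $\cK$, let $X'$ be a smooth projective variety, and let $p\colon C\times X'\to C$ be the projection. Fix a vector bundle $Q'$ on $X'$, denote its pullback to $C\times X'$ by the same letter, and put $U=H^0(X',Q')^*$.

For a finite subscheme $T\subset C\times X'$, consider the torsion sheaves $\cT=p_*(Q'|_T)$ and $\cT^\vee=\mathcal{H}om(\cT,\cK/\cO_C)$. The evaluation map $U^*\otimes\cO_C\to\cT$ has a transpose $\epsilon\colon\cT^\vee\to U\otimes(\cK/\cO_C)$. Define
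\[
\cF_T=\{(\Phi,\rho)\in(U\otimes\cK)\oplus\cT^\vee:\ \Phi\equiv\epsilon(\rho)\bmod U\otimes\cO_C\}.
\]
This is a coherent sheaf, possibly with torsion, and there is an exact sequence
\begin{equation}\label{eq F}
0\to U\otimes\cO_C\to\cF_T\to\cT^\vee\to0 .
\end{equation}
We write $\overline\cF_T\subset U\otimes\cK$ for its image under the first projection, which is its quotient by torsion.

\begin{lem}\label{lem rel}
For every vector bundle $Q$ on $C$,
\[
\rel(Q\boxtimes Q',T)=h^0(\cF_T\otimes Q^*\otimes K_C)-h^1(Q)\dim U .
\]
\end{lem}

\begin{proof}
Tensor \eqref{eq F} with $Q^*\otimes K_C$. Taking sums of residues identifies $H^0(\cT^\vee\otimes Q^*\otimes K_C)$ with the dual of $H^0((Q\boxtimes Q')|_T)$, and $U\otimes H^1(Q^*\otimes K_C)$ with the dual of $H^0(Q\boxtimes Q')$. The connecting map becomes the transpose of restriction, so its kernel has dimension $\rel(Q\boxtimes Q',T)$.
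\end{proof}

\begin{nrmk}\label{rmk functorial}
The following are immediate from the definition.
\begin{itemize}
\item[(a)] If $T\subseteq T'$, then $\cF_T\subseteq\cF_{T'}$.
\item[(b)] If $u\colon\Gamma\to C$ is a finite map of curves, then $\cF_{(u\times\mathrm{id})^{-1}T}=u^*\cF_T$.
\item[(c)] If $T$ and $T'$ are disjoint, then $\overline\cF_{T\sqcup T'}=\overline\cF_T+\overline\cF_{T'}$.
\end{itemize}
\end{nrmk}

\begin{nt}\label{nt step}
Until the end of Subsection \ref{subsec positivity}, we take $C=C_j$, of genus $g\ge g_*$, and we assume that $X'$ and $Q'$ are defined over $\kk_j'$. We put $\ell=\lfloor g/200\rfloor$. We fix a finite set $Z\subset C\times X'$ and an auxiliary curve $\Gamma$ for $p(Z)$, with projections $u,v$ of degree $\gamma$. Let
\[
Z_\Gamma=(u\times\mathrm{id})^{-1}Z\ \sqcup\ (v\times\mathrm{id})^{-1}Z\ \subset\ \Gamma\times X'.
\]
By Lemma \ref{lem aux}, the union is disjoint and $mZ_\Gamma$ is the union of the two inverse images of $mZ$.

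Let $E$ be an effective divisor on $C$ disjoint from $p(Z)$. A global section of $\cF_{mZ}(E)$ is a pair $(\Phi,\rho)$ in which $\Phi$ is a $U$-valued rational function, with principal parts $\epsilon(\rho)$ on $p(Z)$ and with its other poles bounded by $E$. We attach two numbers to these sections:
\[
s(m,E)=\dim_\CC H^0(\cF_{mZ}(E))/U,\qquad
\kappa(m,E)=\dim_\cK\big(\text{$\cK$-span of the differentials }d\Phi\big).
\]
Clearly $\kappa(m,E)\le\dim U$. By Lemma \ref{lem rel}, $s(m,E)\ge\rel(K_C(-E)\boxtimes Q',mZ)$.
\end{nt}

\subsection{Differentiating relations}

When $\kappa$ is large, Schiffer derivations produce many new sections.

\begin{lem}\label{lem differentiate}
Let $A$ be a sum of $N$ general points of $C$. Then
\[
s(m+1,E+E_{\mathrm{red}}+A)\ge N\kappa(m,E).
\]
\end{lem}

\begin{proof}
Let $(\Phi,\rho)$ be a global section of $\cF_{mZ}(E)$, let $a\in A$ and put $\delta=\delta_{j,a}$. Write $\cT_m=p_*(Q'|_{mZ})$. The derivation $\delta$ is regular along $p(Z)$ and sends $I_Z^{m+1}Q'$ into $I_Z^mQ'$. So it induces an additive map $\cT_{m+1}\to\cT_m$, and it acts on the stalks of $\cK/\cO_C$ at $p(Z)$. For a section $t$ of $\cT_{m+1}$ with image $\bar t$ in $\cT_m$, put
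\[
\rho'(t)=\delta(\rho(\bar t))-\rho(\delta t).
\]
By the Leibniz rule, $\rho'$ is $\cO_C$-linear.

Choose a basis of $H^0(Q')$ defined over $\kk'_j$, and let $\delta$ act on $\Phi$ coordinatewise in the dual basis. Each basis element $\eta$ satisfies $\delta\eta=0$, so $\rho'(\eta)=\delta(\rho(\eta))$. Thus $\delta\Phi$ has principal parts $\epsilon(\rho')$ on $p(Z)$. At the points of $E$, the order of the pole increases by at most one. At $a$, the function $\delta\Phi$ has principal part $z^{-1}(\partial_z\Phi)(a)$, and it has no further poles. Hence $(\delta\Phi,\rho')$ is a global section of $\cF_{(m+1)Z}(E+E_{\mathrm{red}}+a)$.

Since $a$ is general, the vectors $(\partial_z\Phi)(a)$ fill a subspace of $U$ of dimension $\kappa(m,E)$. Taking principal parts along $A$ therefore maps $H^0(\cF_{(m+1)Z}(E+E_{\mathrm{red}}+A))/U$ onto a space of dimension at least $N\kappa(m,E)$.
\end{proof}

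\subsection{Gaining positivity}\label{subsec positivity}

When $\kappa$ is small, we find a subsheaf of large degree on the auxiliary curve. Degrees of coherent sheaves include the length of the torsion.

\begin{lem}\label{lem positivity}
Put $s=s(m,E)$ and $\kappa=\kappa(m,E)$. Suppose that $\deg E\le\ell$ and $\kappa\le s/\sqrt g$. Then the sheaf $\cF_{mZ_\Gamma}$ on $\Gamma$ has a coherent subsheaf $\cG$ with
\[
\deg\cG-\gamma\ell\rk\cG\ge\gamma s/4 .
\]
\end{lem}

\begin{proof}
Write $\cF=\cF_{mZ}$. Each global section $(\Phi,\rho)$ of $\cF(E)$ gives a $U$-valued rational function $\Phi(x)-\Phi(y)$ on $C\times C$. Let $e$ be the dimension of the span of these functions over $\CC(C\times C)$.

\medskip
\noindent\emph{Case 1: $e\le s/4$.}
Fix a general point $y\in C$. The global sections of $\cF(E)$ with $\Phi(y)=0$ form a space of dimension $s$, and they generate a subsheaf $\cE$ of rank at most $e$. Let $\cE^+\subseteq\cE$ be the part of the Harder--Narasimhan filtration with slopes greater than $(g-1)/32$, torsion included. Denote its degree and rank by $d^+$ and $r^+$. As $(g-1)/32\ge6\ell$, we have $d^+\ge6\ell r^+$.

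Proposition \ref{prop small slope} gives $h^0(\cE/\cE^+)\le2e\le s/2$. A semistable bundle of rank $r$ and slope $\mu\ge0$ has at most $(\mu+1)r$ independent sections, since no non-zero section vanishes to order greater than $\mu$ at a point. Therefore
\[
s/2\le h^0(\cE^+)\le d^++r^+\le7d^+/6 .
\]
The subsheaf $\cG_0=\cE^+(-E)$ of $\cF$ thus satisfies
\[
\deg\cG_0-\ell\rk\cG_0\ge d^+-2\ell r^+\ge2d^+/3\ge s/4 .
\]
By Remark \ref{rmk functorial}(a) and (b), we may take $\cG=u^*\cG_0$.

\medskip
\noindent\emph{Case 2: $e>s/4$.}
Consider the subsheaf $\cH=\mathrm{pr}_1^*\overline\cF+\mathrm{pr}_2^*\overline\cF$ of $U\otimes\CC(C\times C)$. Near any point outside the finite set $p(Z)\times p(Z)$, one of the two summands is $U\otimes\cO$, so $\cH$ equals the other and is locally free. The curve $\Gamma$ avoids this finite set, and $\cH|_\Gamma=\overline\cF_{mZ_\Gamma}$ by Remark \ref{rmk functorial}. Put $E'=E\times C+C\times E$.

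Choose global sections $(\Phi_1,\rho_1),\dots,(\Phi_e,\rho_e)$ of $\cF(E)$ such that
\[
\omega=\big(\Phi_1(x)-\Phi_1(y)\big)\wedge\dots\wedge\big(\Phi_e(x)-\Phi_e(y)\big)
\]
is non-zero. It is a section of $(\bigwedge^e\cH)(eE')$ outside $p(Z)\times p(Z)$. Let $R$ be the divisorial part of its zero scheme.

We estimate the multiplicity of $\Delta$ in $R$. Near a general point $y$, the derivatives of the $\Phi_i$ are sections of a subbundle of $U\otimes\cO_C$ of rank $\kappa$. So, in the complex span of the $\Phi_i$, the functions $\Phi$ for which $\Phi-\Phi(y)$ vanishes to order at least $t+1$ at $y$ form a subspace of dimension at least $e-t\kappa$. Using a basis adapted to these subspaces, we see that $\omega|_{C\times\{y\}}$ vanishes at $x=y$ to order at least
\[
\sum_{t\ge0}\max(e-t\kappa,0)\ge\frac{e^2}{2\kappa}\ge\frac{e\sqrt g}{8}.
\]
As $y$ is general, $\Delta$ appears in $R$ with at least this multiplicity. Since $\Gamma$ is ample and $\Gamma\cdot\Delta\ge\gamma\sqrt g$, it follows that $R\cdot\Gamma\ge e\gamma g/8$.

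As a section of $(\bigwedge^e\cH)(eE'-R)$, the form $\omega$ has finitely many zeros and is decomposable at every point. Its restriction to $\Gamma$ therefore defines a subbundle of $\cH|_\Gamma$ of rank $e$ and degree at least $(R-eE')\cdot\Gamma$. Let $\cG$ be the inverse image of this subbundle in $\cF_{mZ_\Gamma}$. Since $E'\cdot\Gamma\le2\gamma\ell$, we obtain
\[
\deg\cG-\gamma\ell\rk\cG\ge e\gamma(g/8-3\ell)\ge e\gamma\ge\gamma s/4.\qedhere
\]
\end{proof}

The two lemmas combine as follows.

\begin{prop}\label{prop step}
Let $a\in C\setminus p(Z)$ and suppose that $r=\rel(K_C(-a)\boxtimes Q',mZ)$ is positive. Let $k\ge1$ be an integer such that
\[
\dim U\le g^{(k-2)/4}\,r\qquad\text{and}\qquad(k+1)\big(1+k\lceil g^{3/4}\rceil\big)\le\ell .
\]
Then every vector bundle $Q$ of rank $q$ on $\Gamma$ with $H^1(Q)=0$ and $h^0(Q)\le q\gamma\ell$ satisfies
\[
\rel\big(Q\boxtimes Q',(m+k)Z_\Gamma\big)\ge q\gamma r/4 .
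\]
\end{prop}

\begin{proof}
Put $N=\lceil g^{3/4}\rceil$ and $E_0=a$. Let $E_{i+1}$ be the sum of $E_i$, $(E_i)_{\mathrm{red}}$ and $N$ general points. For $i\le k$ we have $\deg E_i\le(i+1)(1+iN)\le\ell$. Write $s_i=s(m+i,E_i)$ and $\kappa_i=\kappa(m+i,E_i)$, so that $s_0\ge r$.

If $\kappa_i>s_i/\sqrt g$, then $s_{i+1}\ge g^{1/4}s_i$ by Lemma \ref{lem differentiate}. This cannot happen for all $i\le k$, for it would give $\kappa_k>g^{(k-2)/4}r\ge\dim U$. Let $i\le k$ be least with $\kappa_i\le s_i/\sqrt g$. Then $s_i\ge r$. By Lemma \ref{lem positivity} and Remark \ref{rmk functorial}(a), the sheaf $\cF_{(m+k)Z_\Gamma}$ has a subsheaf $\cG$ with $\deg\cG-\gamma\ell\rk\cG\ge\gamma r/4$. Lemma \ref{lem rel} and Riemann--Roch on $\Gamma$ now give
\[
\rel\big(Q\boxtimes Q',(m+k)Z_\Gamma\big)\ge\chi(\cG\otimes Q^*\otimes K_\Gamma)=q\deg\cG-\chi(Q)\rk\cG\ge q\gamma r/4.\qedhere
\]
\end{proof}

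The conclusion holds for every bundle $Q$ with the stated numerical properties, although $\cG$ depends on $Z$. We may therefore take $Q$ defined over $\kk_j$. It is then constant for the derivations of the other factors, and this is what allows us to iterate.

\subsection{Separation of sparse sets}

\begin{thm}\label{thm separation}
There is a controlled constant $D$ with the following property. Let $Z\subset X$ be $D$-sparse and let $a_j\in C_j(\kk_j)\setminus p_j(Z)$ for each $j$. Then $Z$ imposes independent conditions on the sections of $K_{C_1}(-a_1)\boxtimes\dots\boxtimes K_{C_n}(-a_n)$, and in particular on those of $K_X$.
\end{thm}

\begin{proof}
Put $k=8n\tau+2$, $m_j=1+jk$ and $\ell_j=\lfloor g_j/200\rfloor$. Choose a controlled constant $M\ge400\cdot2^n(m_n+n+1)$, and let $D$ be given by Proposition \ref{prop seshadri}. We may assume that $Z$ is non-empty, so that $g_j\ge D$ for all $j$. After enlarging the controlled constant $D$, we then have
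\[
g_j\ge g_*,\qquad\ell_j\ge g_j/400,\qquad(k+1)\big(1+k\lceil g_j^{3/4}\rceil\big)\le\ell_j .
\]

Let $\Gamma_j$ be an auxiliary curve for $p_j(Z)$, with projections of degree $\gamma_j$. For $0\le j\le n$, put
\[
X_j=\Gamma_1\times\dots\times\Gamma_j\times C_{j+1}\times\dots\times C_n .
\]
Choosing one of the two projections for each of $\Gamma_1,\dots,\Gamma_j$ gives $2^j$ finite maps $X_j\to X$. Let $Z_j\subset X_j$ be the union of the inverse images of $Z$ under these maps.

Let $L_j$ be a line bundle of degree $\gamma_j\ell_j$ on $\Gamma_j$, and put $L=L_1\boxtimes\dots\boxtimes L_n$. For each of the maps $\pi\colon X_n\to X$, the class $400L-\pi^*H$ is nef. If $Y$ is an irreducible curve in $X_n$, then Proposition \ref{prop seshadri}, applied to the cycle $\pi_*Y$, gives
\[
400\,L\cdot Y\ge H\cdot\pi_*Y\ge M\sum_{z\in\pi^{-1}Z}\mult_zY .
\]
Summing over the $2^n$ maps $\pi$ shows that $L$, $Z_n$ and $m_n$ satisfy the hypothesis of Proposition \ref{prop interpolation}. Let $Q_1,\dots,Q_n$ be the resulting bundles, of rank $q$, and put
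\[
r_j=\rel\big(Q_1\boxtimes\dots\boxtimes Q_j\boxtimes K_{C_{j+1}}(-a_{j+1})\boxtimes\dots\boxtimes K_{C_n}(-a_n),\ m_jZ_j\big).
\]
Then $r_n=0$, and we must show that $r_0=0$.

Suppose that $r_0\ge1$. We prove by induction on $j$ that $r_j\ge\prod_{i\le j}(q\gamma_i/4)$, which is absurd for $j=n$. Assume this for $j-1$. Write $X_{j-1}=C_j\times X'$, and let $Q'$ be the exterior product of the $Q_i$ with $i<j$ and the $K_{C_i}(-a_i)$ with $i>j$. Both $X'$ and $Q'$ are defined over $\kk'_j$. The projection of $Z_{j-1}$ to $C_j$ is $p_j(Z)$, and $(Z_{j-1})_{\Gamma_j}=Z_j$. Moreover,
\[
h^0(Q')\le\prod_{i<j}(q\gamma_i\ell_i)\prod_{i>j}g_i\le4^ng_{[n]}\,r_{j-1}\le g_j^{2n\tau}r_{j-1}=g_j^{(k-2)/4}r_{j-1}.
\]
So Proposition \ref{prop step} applies, and gives $r_j\ge q\gamma_jr_{j-1}/4$.
\end{proof}

\section{Gonality and degree of irrationality}\label{sec proof}

We now close the induction and deduce the applications. Let $B$ be a curve of any genus defined over $\kk_0$. Let $W$ be a curve with non-constant maps $\varphi\colon W\to B$ and $f_j\colon W\to C_j$ for all $j$. Put $f=(f_1,\dots,f_n)$ and $K_{W/B}=K_W\otimes\varphi^*K_B^{-1}$. The following lemma is the argument of Ein and Voisin, written with Schiffer derivations.

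\begin{lem}\label{lem ein voisin}
There are points $a_j\in C_j(\kk_j)$ and a non-zero map
\[
\iota\colon f^*\big(K_{C_1}(-a_1)\boxtimes\dots\boxtimes K_{C_n}(-a_n)\big)\longrightarrow K_{W/B}.
\]
\end{lem}

\begin{proof}
Put $\psi=(\varphi,f)\colon W\to B\times X$. Let $\delta$ be a linear combination of the $\delta_{j,a}$, for a fixed $j$, acting on $B\times X$. Since $W$ is smooth, $\delta|_\CC$ extends locally to a derivation $\delta_W$ of $\cO_W$. The map
\[
h\longmapsto\psi^*(\delta h)-\delta_W(\psi^*h)
\]
is a $\CC$-linear derivation, so it is a rational section $\nu(\delta)$ of $\psi^*T_{B\times X}$. For $\delta=\delta_{j,a}$, its poles are bounded by $f_j^*a$. Changing $\delta_W$ alters $\nu(\delta)$ by a section of $d\psi(T_W)$. Hence, given one such derivation $\delta_j$ for each $j$, the product
\[
d\psi\wedge\nu(\delta_1)\wedge\dots\wedge\nu(\delta_n)
\]
is a globally defined rational section of $K_{W/B}\otimes f^*K_X^{-1}$, and it is multilinear in the $\delta_j$.

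By Lemma \ref{lem schiffer}, we may take each $\delta_j$ to be a non-zero vector field on $C_j$ with simple poles in $C_j(\kk_j)$. The product is then non-zero, because $\varphi$ and the $f_j$ are non-constant. By multilinearity, it is non-zero for some choice $\delta_j=\delta_{j,a_j}$ with $a_j\in C_j(\kk_j)$. For this choice its poles are bounded by $\sum_jf_j^*a_j$, so it defines $\iota$.
\end{proof}

\begin{thm}\label{thm main}
For every $n$ there is an integer $a$ with the following property. Let $(C_1,\dots,C_n)$ be generic over $\kk_0$, with $\max_jg_j\le(\min_jg_j)^\tau$ for an integer $\tau\ge2$, and let $B$ be a curve defined over $\kk_0$. If $W$ is a curve dominating all the $C_j$, then every non-constant map $\varphi\colon W\to B$ satisfies
\[
\deg\varphi\ge\tau^{-a}\,g_1\cdots g_n .
\]
\end{thm}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. The hypotheses pass to subfamilies, so there is a controlled constant $\Lambda$ such that the bound holds with factor $1/\Lambda$ for fewer than $n$ curves. In particular $(*)$ holds, and the results of Sections \ref{sec seshadri} and \ref{sec relations} are available. Let $D$ be given by Theorem \ref{thm separation}. Replacing $W$ by the normalization of its image in $B\times X$, we may assume that $(\varphi,f)$ is birational onto its image. Put $d=\deg\varphi$. We will show that $d>g_{[n]}/(2\Lambda D)$.

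Let $a_j$ and $\iota$ be as in Lemma \ref{lem ein voisin}. Choose two general points $y,y'\in B$ and put $Z=f(\varphi^{-1}\{y,y'\})$. Then $Z$ consists of $2d$ distinct points and $a_j\notin p_j(Z)$. At the points of $\varphi^{-1}\{y,y'\}$, the map $\iota$ does not vanish and $\varphi$ is \'etale, so $K_{W/B}$ is canonically trivial there.

Let $\sigma$ be a section of $K_{C_1}(-a_1)\boxtimes\dots\boxtimes K_{C_n}(-a_n)$. The trace map $\varphi_*K_{W/B}\to\cO_B$ sends $\iota(f^*\sigma)$ to a regular function on $B$, which is constant. Therefore
\[
\sum_{x\in\varphi^{-1}(y)}\iota(f^*\sigma)(x)=\sum_{x\in\varphi^{-1}(y')}\iota(f^*\sigma)(x).
\]
This is a non-trivial linear relation among the values of $\sigma$ on $Z$. By Theorem \ref{thm separation}, $Z$ is not $D$-sparse. So for some $S\ne\emptyset$, there is an $S$-fibre containing more than $g_S/D$ points of $Z$.

Let $W_S$ be the normalization of the image of $W$ in $B\times\prod_{j\notin S}C_j$. Since $y$ is general, distinct points of $W_S$ over $y$ have distinct images in $\prod_{j\notin S}C_j$, and similarly for $y'$. Hence an $S$-fibre contains at most $2\deg(W\to W_S)$ points of $Z$. Applying the induction hypothesis to $W_S$, we conclude that
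\[
d=\deg(W\to W_S)\cdot\deg(W_S\to B)>\frac{g_S}{2D}\cdot\frac{g_{[n]\setminus S}}{\Lambda}=\frac{g_{[n]}}{2\Lambda D}.\qedhere
\]
\end{proof}

Taking $B=\PP^1$ and $\kk_0=\overline\QQ$ gives part (1) of the main theorem. Lemma \ref{lem degree} and Theorem \ref{thm separation} are now unconditional, and they give parts (2) and (3).

\begin{cor}\label{cor irr}
Let $a$ be as in Theorem \ref{thm main}. Every irreducible variety $V$ with a dominant rational map to $X$ satisfies $\irr(V)\ge\tau^{-a}g_1\cdots g_n$. Moreover, the degree of irrationality, the stable degree of irrationality and the connecting gonality of $X$ all lie between
\[
\tau^{-a}g_1\cdots g_n\qquad\text{and}\qquad\prod_{j=1}^n\left\lfloor\frac{g_j+3}{2}\right\rfloor .
\]
\end{cor}

\begin{proof}
Let $V\dashrightarrow\PP^{\dim V}$ be dominant of degree $d$. Choose a general point of $V$ and a tangent vector there whose image in each $C_j$ is non-zero. Its image in $\PP^{\dim V}$ is tangent to a line. The component of the inverse image of this line through the chosen point dominates all the $C_j$, and it has degree at most $d$ over the line. Theorem \ref{thm main} gives the first assertion, which applies in particular to $V=X\times\PP^N$.

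An irreducible curve through two general points of $X$ also dominates all the $C_j$, so the same lower bound holds for the connecting gonality. Finally, the three invariants are at most $\irr(X)$ (see \cite{BDELU}), and the product of pencils of minimal degree is a map $X\to(\PP^1)^n$ of the stated degree.
\end{proof}

We close with two questions that the proof leaves open.

\begin{nrmk}
The integer $\tau$ enters only through the number $k$ of differentiations in Proposition \ref{prop step}. The number of sections grows by a factor $g_j^{1/4}$ at each step, and it must outgrow the product of the other genera. We expect that the constant in the main theorem can be taken to depend on $n$ alone, but we have not proved this. Our constants are also far too small to decide whether $\irr(X)=\prod_j\gon(C_j)$.
\end{nrmk}

\begin{nrmk}
The independence of the factors is used to keep the curves $\Gamma_i$ and the bundles $Q_i$ fixed while $C_j$ varies. The argument therefore does not apply to the power $C^n$ of a single very general curve of genus $g$. It would be interesting to know whether $\irr(C^n)$ is also comparable to $g^n$.
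\end{nrmk}

\end{document}
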